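\documentclass[a4paper,11pt]{article}
\usepackage{amssymb,amsmath}
\usepackage{fullpage}

\newtheorem{theorem}{Theorem}
\newtheorem{problem}{Problem}
\newtheorem{claim}{}[theorem]
\newtheorem{cor}{Corollary}
\newtheorem{lemma}{Lemma}
\newtheorem{conjecture}{Conjecture}
\newtheorem{proposition}{Proposition}
\newcommand{\sm}{\setminus}
\newcommand{\es}{\emptyset}
\newenvironment{proof}{\noindent{\it Proof. }}{\hfill$\Box$\vspace{2ex}}

\title{A quadratic $\chi$-binding function for graphs\\ with no induced five-vertex path}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $\chi(G)$ and $\omega(G)$ be the chromatic number and the clique number of a graph $G$, and let $P_5$ be the path on five vertices. Gy\'arf\'as asked how large $\chi(G)$ can be, in terms of $\omega(G)$, when $G$ has no induced $P_5$. Nguyen recently showed that some polynomial bound holds, while Choudum, Karthick and Shalu conjectured in 2007 that a quadratic one does. In this paper we prove their conjecture: every $P_5$-free graph $G$ satisfies $\chi(G)\le\binom{\omega(G)+1}{2}$. This is exactly the bound predicted by Ho\`ang's conjecture that such graphs are perfectly divisible, and it is optimal up to a factor of $O(\log\omega(G))$. It follows that the Erd\H{o}s--Hajnal exponent of $P_5$ equals $1/3$. We also deduce that excluding a tree $T$ gives a quadratic $\chi$-binding function if and only if $T$ is an induced subgraph of $P_5$ or of the fork.
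\end{abstract}

\medskip
\noindent{\bf Keywords}: $P_5$-free graphs; Fork-free graphs; Chromatic number; Clique number; Perfect divisibility.

\section{Introduction}

All graphs are finite and simple. We write $P_n$, $C_n$ and $K_n$ for the path, the cycle and the complete graph with $n$ vertices, $\overline{G}$ for the complement of $G$, and $kG$ for the disjoint union of $k$ copies of $G$. The chromatic number, clique number and independence number of $G$ are $\chi(G)$, $\omega(G)$ and $\alpha(G)$. A graph is \emph{$H$-free} if none of its induced subgraphs is isomorphic to $H$, and \emph{$(H,H')$-free} if it is both $H$-free and $H'$-free. A function $f$ is a \emph{$\chi$-binding function} for a class of graphs if each member $G$ of the class satisfies $\chi(G)\le f(\omega(G))$.

Following Ho\`ang \cite{Hoang18}, a graph is \emph{perfectly divisible} if each of its nonnull induced subgraphs has a set of vertices that induces a perfect graph and meets all its maximum cliques. Induction on the clique number shows that a perfectly divisible graph $G$ satisfies
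\begin{equation}\label{eq:bound}
\chi(G)\le\binom{\omega(G)+1}{2}.
\end{equation}

For which trees $T$ do the $T$-free graphs satisfy \eqref{eq:bound}, or any quadratic bound? The question turns on the three trees with five vertices. The star $K_{1,4}$ is ruled out by lower bounds on Ramsey numbers. The second tree is the \emph{fork}, which arises from $P_4$ by attaching a leaf to an inner vertex. Karthick, Kaufmann and Sivaraman \cite{KKS} used perfect divisibility to obtain quadratic bounds for several classes of fork-free graphs, and recorded Sivaraman's conjecture that all fork-free graphs are perfectly divisible. Liu, Schroeder, Wang and Yu \cite{LSWY} then found a quadratic bound for the whole class, and Liu, Sun, Wang, Wu and Zeng \cite{LSWWZ} have now proved the conjecture.

The third tree is $P_5$, and it has been much harder to handle. The following question goes back to Gy\'arf\'as \cite[Problem 2.7]{Gy}.

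\begin{problem}\label{prob:gy}
How fast does the smallest $\chi$-binding function for the class of $P_5$-free graphs grow?
\end{problem}

Choudum, Karthick and Shalu \cite{CKS} proposed an upper bound.

\begin{conjecture}\label{conj:cks}
There is a constant $c$ such that every $P_5$-free graph $G$ satisfies $\chi(G)\le c\,\omega(G)^2$.
\end{conjecture}

Ho\`ang \cite{Hoang26} made the stronger conjecture that $P_5$-free graphs are perfectly divisible. The main results on these questions so far are as follows, where $G$ is $P_5$-free and $\omega=\omega(G)$.

\begin{itemize}\itemsep=0pt
\item Gy\'arf\'as \cite{Gy} proved that $\chi(G)\le 4^{\omega-1}$. Esperet, Lemoine, Maffray and Morel \cite{ELMM} lowered this to $5\cdot3^{\omega-3}$ for $\omega\ge3$.

\item Scott, Seymour and Spirkl \cite{SSS} proved that $\chi(G)\le\omega^{\log_2\omega}$ for $\omega\ge 3$.

\item Nguyen, Scott and Seymour \cite{NSS} proved the Erd\H{o}s--Hajnal conjecture for $P_5$: for some absolute constant $\varepsilon>0$, the graph $G$ has a clique or a stable set of size at least $|V(G)|^{\varepsilon}$.

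\item Building on that theorem, Nguyen \cite{Nguyen} proved that $\chi(G)\le\omega^d$ for some absolute constant $d$. Even for $(P_5,C_5)$-free graphs, the smallest exponent we are aware of is $24$, due to Lan and Zhong \cite{LZ}.

\item The bound \eqref{eq:bound} is known for several subclasses, including $2K_2$-free graphs (Wagon \cite{Wagon}), $(P_5,\overline{P_5})$-free graphs (Fouquet, Giakoumakis, Maire and Thuillier \cite{FGMT}), and $(P_5,\text{bull})$-free graphs (Chudnovsky and Sivaraman \cite{CS}).
\end{itemize}

Here we prove Conjecture~\ref{conj:cks}, and so answer Problem~\ref{prob:gy} up to a logarithmic factor. Our results are the following.
\begin{itemize}\itemsep=0pt
\item[(i)] Every $P_5$-free graph $G$ satisfies $\chi(G)\le\binom{\omega(G)+1}{2}$.
\item[(ii)] The smallest $\chi$-binding function for $P_5$-free graphs is $\omega^{2-o(1)}$.
\item[(iii)] Every $P_5$-free graph with $n$ vertices has a clique or a stable set of size at least $n^{1/3}$, and the exponent $1/3$ cannot be increased.
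\item[(iv)] For a tree $T$, the $T$-free graphs have a quadratic $\chi$-binding function if and only if $T$ is an induced subgraph of $P_5$ or of the fork. In that case they satisfy \eqref{eq:bound}.
\end{itemize}

The proof of (i) is elementary and does not rely on any of the theorems above, but it borrows several ideas. Our colors are pairs of elements of a maximum clique, as in Wagon's proof \cite{Wagon}. We handle homogeneous sets by passing to vertex weights, as Chudnovsky and Sivaraman do in \cite{CS}. The absence of $P_5$ is used only through a folklore observation (\ref{cl:p5} below; compare \cite{Nguyen}). Finally, the proof of Lemma~\ref{lem:hall} is modeled on Rado's proof of Hall's theorem \cite{Rado}.

\section{Preliminaries}

Let $G$ be a graph, and let $G[X]$ denote the subgraph induced on $X\subseteq V(G)$. No vertex is adjacent to itself, and the empty set counts as a clique. We identify components with their vertex sets. The notation $v_1$-$v_2$-$\cdots$-$v_n$ stands for an induced path with its vertices in this order. Two disjoint sets are \emph{complete} to each other if all edges between them are present, and \emph{anticomplete} if none is. A vertex outside $X$ is \emph{mixed} on $X$ if it has both a neighbor and a nonneighbor in $X$.

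A \emph{module} of $G$ is a nonempty set $X\subseteq V(G)$ on which no vertex of $V(G)\sm X$ is mixed. Thus the modules are the homogeneous sets together with $V(G)$ and the singletons. Two disjoint modules are complete or anticomplete to each other. We call a nonempty set $X$ \emph{solid} if both $G[X]$ and its complement are connected. In particular, singletons are solid. We need two standard facts.

\begin{lemma}\label{lem:mod}
Let $Y$ be a module of a graph $G$.
\begin{itemize}\itemsep=0pt
\item[(a)] Every module of $G[Y]$ is a module of $G$.
\item[(b)] If $X$ is a solid module of $G$ that meets $Y$, then $X\subseteq Y$ or $Y\subseteq X$.
\end{itemize}
\end{lemma}
\begin{proof}
Part (a) is immediate. For (b), suppose that $X\sm Y\neq\es$ and that $y\in Y\sm X$. Passing to the complement if necessary, we may assume that $y$ is complete to $X$. Each vertex of $X\sm Y$ then has a neighbor in $Y$, and so is complete to $Y$. Hence $X\sm Y$ is complete to $X\cap Y$, although $X$ is solid.
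\end{proof}

A \emph{weighting} of $G$ is a function $w$ from $V(G)$ to the nonnegative integers. We write $w(X)=\sum_{v\in X}w(v)$, and $\omega(G,w)$ is the largest weight of a clique. For an integer $n\ge0$, put
\[
\tau(n)=\binom{n+1}{2}=1+2+\cdots+n.
\]
A \emph{triangular coloring} of $(G,w)$ assigns to each vertex $v$ a set of at least $\tau(w(v))$ colors, in such a way that adjacent vertices receive disjoint sets.

The next three theorems are needed only for the consequences in Section~\ref{sec:cons}.

\begin{theorem}[\cite{Kim}]\label{thm:kim}
There is $c>0$ such that, for all large $k$, some triangle-free graph $J$ with $\alpha(J)\le k$ has at least $ck^2/\log k$ vertices.
\end{theorem}

\begin{theorem}[\cite{Kriv,Spencer}]\label{thm:ramsey}
Let $F$ be a graph with $p\ge3$ vertices and $q\ge p$ edges. There is $c>0$ such that, for all large $k$, some graph $J$ with $\alpha(J)\le k$ and with no subgraph (induced or not) isomorphic to $F$ has at least $c(k/\log k)^{(q-1)/(p-2)}$ vertices.
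\end{theorem}

\begin{theorem}[\cite{LSWWZ}]\label{thm:fork}
Fork-free graphs are perfectly divisible, and therefore satisfy \eqref{eq:bound}.
\end{theorem}

\section{The class of $P_5$-free graphs}

\subsection{A Hall-type lemma}

We begin with a lemma that holds in every graph. A \emph{list assignment} $A$ of a graph $F$ gives each vertex $x$ a finite set $A(x)$ of integers, called \emph{labels}. For $Q\subseteq V(F)$, put $A(Q)=\bigcup_{x\in Q}A(x)$. For a label $j$, a \emph{$j$-component} of $A$ is a component of the subgraph induced on $\{x: j\in A(x)\}$.

We say that $A$ is \emph{modular} if, for every $j$, all $j$-components of $A$ are modules of $F$. A vertex that is mixed on a connected set is mixed on one of its edges. Hence $A$ is modular if and only if
\begin{equation}\label{eq:modular}
A(x)\cap A(x')\subseteq A(u)\quad\text{for every induced path $u$-$x$-$x'$ of $F$.}
\end{equation}

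\begin{lemma}\label{lem:hall}
Let $z$ be a weighting of a graph $F$, let $m\ge0$ be an integer, and let $A$ be a modular list assignment such that $z(Q)\le m+|A(Q)|$ for every clique $Q$. Then there is a modular list assignment $S$, with $S(x)\subseteq A(x)$ for all $x$, such that:
\begin{itemize}\itemsep=0pt
\item[(a)] $z(Q)\le m+|S(Q)|$ for every clique $Q$; and
\item[(b)] for every label $j$, all $j$-components of $S$ are solid.
\end{itemize}
\end{lemma}
\begin{proof}
Among the modular list assignments $S$ that satisfy (a) and have $S(x)\subseteq A(x)$ for all $x$, choose one with $\sum_x|S(x)|$ minimum. Suppose that some $j$-component $C$ of $S$ is not solid. Since $F[C]$ is connected, $C$ splits into two nonempty sets $C_1,C_2$ that are complete to each other. By Lemma~\ref{lem:mod}(a), both are modules of $F$, and so are the components of $F[C_1]$ and $F[C_2]$.

It follows that deleting $j$ from the lists of all vertices of $C_1$ leaves a modular list assignment. By minimality, this assignment violates (a) for some clique $Q_1$. Doing the same with $C_2$, we obtain cliques $Q_1,Q_2$ such that
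\begin{equation}\label{eq:tight}
z(Q_r)=m+|S(Q_r)|\quad\text{and}\quad \es\neq\{x\in Q_r: j\in S(x)\}\subseteq C_r\qquad(r=1,2).
\end{equation}
Let $R$ consist of the vertices of $Q_2\sm Q_1$ that are complete to $Q_1$, and put $Q'=Q_1\cup R$ and $Q''=Q_2\sm R$. These two sets are cliques, and
\[
z(Q')+z(Q'')=z(Q_1)+z(Q_2),\qquad S(Q')\cup S(Q'')=S(Q_1)\cup S(Q_2).
\]
We show that $S(Q')\cap S(Q'')$ is a proper subset of $S(Q_1)\cap S(Q_2)$.

Let $h\in S(Q')\cap S(Q'')$. Then $h\in S(Q_2)$. Suppose that $h\notin S(Q_1)$. Then $h\in S(x)\cap S(x')$ for some $x\in R$ and some $x'\in Q_2\sm(R\cup Q_1)$. Since $x'\notin R$, it has a nonneighbor $u\in Q_1$. Now $u$-$x$-$x'$ is an induced path and $h\notin S(u)$, contrary to \eqref{eq:modular}. So $h\in S(Q_1)\cap S(Q_2)$.

By \eqref{eq:tight}, the label $j$ belongs to $S(Q_1)\cap S(Q_2)$. Also $Q_1\cap C$ is a nonempty subset of $C_1$. So every vertex of $Q_1\sm C$ has a neighbor in the module $C$, and is complete to $C$. Thus $C_2$ is disjoint from $Q_1$ and complete to it, which gives $Q_2\cap C_2\subseteq R$. By \eqref{eq:tight} again, $j\notin S(Q'')$, and the inclusion is proper.

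Consequently $|S(Q')|+|S(Q'')|<|S(Q_1)|+|S(Q_2)|$, and hence
\[
z(Q')+z(Q'')=2m+|S(Q_1)|+|S(Q_2)|>2m+|S(Q')|+|S(Q'')|.
\]
So $Q'$ or $Q''$ violates (a), a contradiction.
\end{proof}

\subsection{The coloring theorem}

We now prove our main result, in a weighted form that is suited to induction. Here is the idea. Wagon \cite{Wagon} fixes a maximum clique and, for each pair $a,b$ of its vertices, uses one color on the vertices adjacent to neither $a$ nor $b$. In a $2K_2$-free graph these vertices form a stable set. In a $P_5$-free graph they need not, but their components are modules of the graph induced on the nonneighbors of $a$. When such a component is not solid, Lemma~\ref{lem:hall} decides which parts of it get the color. Each solid module collects the colors it is given and redistributes them inside itself by induction.

\begin{theorem}\label{thm:main}
Let $G$ be a $P_5$-free graph, and let $w$ be a weighting of $G$. Then $(G,w)$ has a triangular coloring that uses at most $\tau(\omega(G,w))$ colors in total.
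\end{theorem}
\begin{proof}
We use induction on $|V(G)|$, the null graph being trivial. A vertex of weight zero needs no color, and an isolated vertex can be given all the colors. So we may assume that all weights are positive and that no vertex is isolated.

Put $k=\omega(G,w)$, and fix a clique $K$ of weight $k$. Let $a_1,\ldots,a_k$ be a sequence in which each $a\in K$ occurs exactly $w(a)$ times. For $v\in V(G)$ and $1\le i\le k$, define
\[
L(v)=\{j: v\text{ is not adjacent to }a_j\},\qquad V_i=\{v\in V(G): i\in L(v)\}.
\]
Note that $a_i\in V_i$, and that $V_i\ne V(G)$ because $a_i$ has a neighbor. Our colors will be the $\tau(k)$ pairs $(i,j)$ with $1\le i\le j\le k$.

\begin{claim}\label{cl:hall}
Every clique $Q$ of $G$ satisfies $w(Q)\le|L(Q)|$.
\end{claim}
Let $K'$ be the set of vertices of $K$ that are adjacent to every vertex of $Q$. Then $K'$ is disjoint from $Q$, and $K'\cup Q$ is a clique. Hence $w(Q)\le k-w(K')=|L(Q)|$. This proves \ref{cl:hall}.

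\begin{claim}\label{cl:p5}
For each $i$, the restriction of $L$ to $V_i$ is a modular list assignment of $G[V_i]$. In other words, for all $i$ and $j$, every component of $G[V_i\cap V_j]$ is a module of $G[V_i]$.
\end{claim}
Otherwise, by \eqref{eq:modular}, there are an induced path $u$-$x$-$x'$ in $G[V_i]$ and a label $j$ such that $a_j$ is adjacent to $u$ but not to $x$ or $x'$. The vertex $a_i$ is adjacent to none of $u,x,x'$. So it is not on this path, and it differs from $a_j$. Then $a_j$ is adjacent to $a_i$, so $a_j$ is not on the path either. But now $a_i$-$a_j$-$u$-$x$-$x'$ is an induced $P_5$. This proves \ref{cl:p5}.

\medskip
Call the sets $V_1,\ldots,V_k$ \emph{roots}. A \emph{piece} is a set that is a root or is a solid module of $G[V_i]$ for some $i$. (A set that arises in several ways counts as one piece.) By \ref{cl:hall}, no list $L(v)$ is empty, so every singleton is a piece.

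\begin{claim}\label{cl:laminar}
Every piece contained in $V_j$ is a module of $G[V_j]$, and the only root contained in $V_j$ is $V_j$ itself. Any two pieces contained in $V_j$ are disjoint or nested.
\end{claim}
If $V_i\subseteq V_j$, then $a_i$ is not adjacent to $a_j$, so $a_i=a_j$ and $V_i=V_j$. Next let $X\subseteq V_j$ be a solid module of $G[V_i]$. Being connected, $X$ lies in a component $C$ of $G[V_i\cap V_j]$, and it is a module of $G[C]$. By \ref{cl:p5}, $C$ is a module of $G[V_j]$, and by Lemma~\ref{lem:mod}(a) so is $X$. The last assertion now follows from Lemma~\ref{lem:mod}(b). This proves \ref{cl:laminar}.

\medskip
If $P$ is a piece and $X$ is maximal among the pieces properly contained in $P$, we call $X$ a \emph{child} of $P$, and $P$ a \emph{parent} of $X$. A piece may have several parents. By \ref{cl:laminar}, roots have no parents, so every child is solid. For each piece $X$, define
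\[
T(X)=\{i: X\subseteq V_i\},\qquad
z(X)=\max_Q\bigl(w(Q)-|L(Q)\sm T(X)|\bigr),
\]
where $Q$ ranges over all cliques contained in $X$. The empty clique and \ref{cl:hall} show that
\begin{equation}\label{eq:z}
0\le z(X)\le|T(X)|.
\end{equation}
Also $T(\{v\})=L(v)$, and hence $z(\{v\})=w(v)$ for every vertex $v$.

\begin{claim}\label{cl:parents}
If a piece $X$ is not a root, then the sets $T(P)$, for the parents $P$ of $X$, partition $T(X)$.
\end{claim}
Each parent $P$ satisfies $T(P)\subseteq T(X)$. Let $i\in T(X)$. By \ref{cl:laminar}, the pieces $P$ with $X\subsetneq P\subseteq V_i$ form a chain, which is nonempty because it contains $V_i$. Its least member is the only parent $P$ of $X$ with $i\in T(P)$. This proves \ref{cl:parents}.

\medskip
Let $P$ be a piece with $|P|\ge2$. By \ref{cl:laminar}, its children partition $P$ into modules of $G[P]$. Let $F_P$ be the graph whose vertices are the children of $P$, two of them being adjacent if they are complete to each other. Picking one vertex from each child gives an induced copy of $F_P$ in $G[P]$. So $F_P$ is $P_5$-free. Since $P$ lies in a root, $F_P$ has fewer vertices than $G$.

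\begin{claim}\label{cl:share}
Let $P$ be a piece with $|P|\ge 2$. There are a weighting $y_P$ of $F_P$ and, for each child $X$ of $P$, a set $S_P(X)\subseteq T(X)\sm T(P)$, such that:
\begin{itemize}\itemsep=0pt
\item[(a)] $S_P(X)\cap S_P(X')=\es$ whenever $X$ and $X'$ are adjacent in $F_P$;
\item[(b)] $|S_P(X)|+y_P(X)\ge z(X)$ for every child $X$; and
\item[(c)] $\omega(F_P,y_P)\le z(P)$.
\end{itemize}
\end{claim}
Put $A(X)=T(X)\sm T(P)$ for each child $X$. We check the hypotheses of Lemma~\ref{lem:hall} for $F_P$, the weighting $z$, the list assignment $A$, and $m=z(P)$.

Fix $i\in T(P)$. Let $U$-$X$-$X'$ be an induced path of $F_P$, and let $j\in A(X)\cap A(X')$. Choose $x\in X$ and $x'\in X'$. For every $u\in U$, the path $u$-$x$-$x'$ is induced in $G[V_i]$, so $j\in L(u)$ by \ref{cl:p5}. Hence $j\in A(U)$, and $A$ is modular.

Let $\mathcal Q$ be a clique of $F_P$. For each $X\in\mathcal Q$, choose a clique $Q_X\subseteq X$ attaining the maximum that defines $z(X)$. The union $Q$ of these cliques is a clique contained in $P$, and
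\[
L(Q)\sm T(P)\subseteq A(\mathcal Q)\cup\bigcup_{X\in\mathcal Q}\bigl(L(Q_X)\sm T(X)\bigr).
\]
Therefore $z(P)\ge w(Q)-|L(Q)\sm T(P)|\ge\sum_{X\in\mathcal Q}z(X)-|A(\mathcal Q)|$, as required.

Let $S_P$ be the list assignment given by Lemma~\ref{lem:hall}. Suppose that (a) fails. Then for some label $j\notin T(P)$, there is a $j$-component $\mathcal C$ of $S_P$ with at least two members. It is a solid module of $F_P$. So the union $Y$ of its members is a solid module of $G[P]$, and hence of $G[V_i]$. Thus $Y$ is a piece. Moreover $Y\neq P$, because $Y\subseteq V_j$ and $j\notin T(P)$. This contradicts the maximality of the children in $\mathcal C$. So (a) holds.

Finally, put $y_P(X)=\max\{0,z(X)-|S_P(X)|\}$, so that (b) holds. For (c), it is enough to consider a clique $\mathcal Q$ of $F_P$ on which $y_P$ is positive. By Lemma~\ref{lem:hall}(a),
\[
y_P(\mathcal Q)=\sum_{X\in\mathcal Q}\bigl(z(X)-|S_P(X)|\bigr)\le\sum_{X\in\mathcal Q}z(X)-|S_P(\mathcal Q)|\le z(P).
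\]
This proves \ref{cl:share}.

\medskip
We now go through the pieces in order of nonincreasing size. To each piece $X$ we give a set $\Phi(X)$ of colors such that
\begin{equation}\label{eq:inv}
|\Phi(X)|\ge\tau(z(X)),\quad\text{and}\quad i,j\in T(X)\text{ for every }(i,j)\in\Phi(X).
\end{equation}
As soon as a piece $P$ with $|P|\ge2$ has been treated, we apply the induction hypothesis to $(F_P,y_P)$. By \ref{cl:share}(c) and \eqref{eq:inv}, this gives sets $\Psi_P(X)\subseteq\Phi(P)$, one for each child $X$ of $P$, such that $|\Psi_P(X)|\ge\tau(y_P(X))$ and children that are adjacent in $F_P$ receive disjoint sets.

If $X$ is a root, let $\Phi(X)$ consist of all colors $(i,j)$ with $i,j\in T(X)$. Then \eqref{eq:inv} follows from \eqref{eq:z}. If $X$ is not a root, then all its parents have been treated. For each parent $P$ put
\[
N_P(X)=\{(i,j): i\in T(P),\ j\in S_P(X),\ i<j\},
\]
and define
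\[
\Phi(X)=\bigcup_{P\text{ parent of }X}\bigl(\Psi_P(X)\cup N_P(X)\bigr).
\]

\begin{claim}\label{cl:source}
Let $P$ be a parent of $X$, and let $(i,j)\in\Phi(X)$ with $i\in T(P)$. If $j\in T(P)$ then $(i,j)\in\Psi_P(X)$, and otherwise $j\in S_P(X)$. Moreover, all the sets $\Psi_{P'}(X)$ and $N_{P'}(X)$, for the parents $P'$ of $X$, are pairwise disjoint.
\end{claim}
Every color in $\Psi_{P'}(X)\cup N_{P'}(X)$ has its first entry in $T(P')$. By \ref{cl:parents}, this entry determines $P'$. The second entry belongs to $T(P')$ for colors in $\Psi_{P'}(X)$. For colors in $N_{P'}(X)$ it belongs to $S_{P'}(X)$, which is disjoint from $T(P')$. This proves \ref{cl:source}.

\begin{claim}\label{cl:count}
The set $\Phi(X)$ just defined satisfies \eqref{eq:inv}.
\end{claim}
Both entries of each color in $\Phi(X)$ lie in $T(X)$ by construction. Put $n=z(X)$. By \eqref{eq:z}, $T(X)$ has at least $n$ elements. Let $i_0<i_1<\cdots<i_{n-1}$ be its $n$ smallest ones. For $0\le r<n$, let $P(r)$ be the parent of $X$ with $i_r\in T(P(r))$, and let $s_r$ be the number of elements of $T(P(r))$ that are smaller than $i_r$.

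The set $S_{P(r)}(X)$ lies in $T(X)\sm T(P(r))$. So it does not contain $i_r$, and at most $r-s_r$ of its elements are smaller than $i_r$. By \ref{cl:share}(b), the number of colors in $N_{P(r)}(X)$ with first entry $i_r$ is therefore at least
\[
|S_{P(r)}(X)|-(r-s_r)\ \ge\ (n-r)-\bigl(y_{P(r)}(X)-s_r\bigr).
\]
For a fixed parent $P$, the numbers $s_r$ with $P(r)=P$ are distinct nonnegative integers. Hence
\[
\sum_{r:\,P(r)=P}\bigl(y_P(X)-s_r\bigr)\le\tau(y_P(X))\le|\Psi_P(X)|.
\]
Since $\sum_{r=0}^{n-1}(n-r)=\tau(n)$, summing over $r$ gives
\[
\sum_P|N_P(X)|\ge\tau(n)-\sum_P|\Psi_P(X)|.
\]
By the disjointness in \ref{cl:source}, $|\Phi(X)|\ge\tau(n)$. This proves \ref{cl:count}.

\medskip
So the construction can be carried out for all pieces. Give each vertex $v$ the set $\Phi(\{v\})$. By \eqref{eq:inv}, it has at least $\tau(z(\{v\}))=\tau(w(v))$ colors. One thing remains to be checked.

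\begin{claim}\label{cl:proper}
If $u$ and $v$ are adjacent, then $\Phi(\{u\})\cap\Phi(\{v\})=\es$.
\end{claim}
Suppose that both sets contain $(i,j)$. By \eqref{eq:inv}, $u,v\in V_i\cap V_j$. Let $C$ be the component of $G[V_i\cap V_j]$ that contains them. By \ref{cl:laminar}, there is a smallest piece $P$ with $\{u,v\}\subseteq P\subseteq V_i$. Let $X$ and $X'$ be the children of $P$ that contain $u$ and $v$, respectively. They are distinct, and they are adjacent in $F_P$.

The set $X$ is a solid module of $G[V_i]$, and $C$ is a module of $G[V_i]$ by \ref{cl:p5}. Since $u\in C\cap X$ and $v\in C\sm X$, Lemma~\ref{lem:mod}(b) gives $X\subseteq C$. So $i,j\in T(Y)$ for every piece $Y\subseteq X$. Take pieces $\{u\}=Y_0,Y_1,\ldots,Y_\ell=X$, each a child of the next. If $(i,j)\in\Phi(Y_{r-1})$, then \ref{cl:source} gives $(i,j)\in\Psi_{Y_r}(Y_{r-1})\subseteq\Phi(Y_r)$. Hence $(i,j)\in\Phi(X)$. In the same way, $(i,j)\in\Phi(X')$.

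Now apply \ref{cl:source} to $X$ and $X'$ with their common parent $P$. If $j\in T(P)$, then $(i,j)\in\Psi_P(X)\cap\Psi_P(X')$, contrary to the choice of $\Psi_P$. Otherwise $j\in S_P(X)\cap S_P(X')$, contrary to \ref{cl:share}(a). This proves \ref{cl:proper}.

\medskip
Thus $v\mapsto\Phi(\{v\})$ is a triangular coloring of $(G,w)$ with at most $\tau(k)$ colors.
\end{proof}

Conjecture~\ref{conj:cks} follows at once.

\begin{cor}\label{cor:main}
Every $P_5$-free graph $G$ satisfies $\chi(G)\le\binom{\omega(G)+1}{2}$.
\end{cor}
\begin{proof}
Apply Theorem~\ref{thm:main} with all weights equal to $1$, and keep one color at each vertex.
\end{proof}

\subsection{Consequences}\label{sec:cons}

We now deduce statements (ii)--(iv) of the introduction. The lower bound in the first corollary is well known.

\begin{cor}\label{cor:order}
Let $f(k)$ be the largest chromatic number of a $P_5$-free graph with clique number at most $k$. There is $c>0$ such that, for all large $k$,
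\[
\frac{ck^2}{\log k}\le f(k)\le\binom{k+1}{2}.
\]
\end{cor}
\begin{proof}
The upper bound is Corollary~\ref{cor:main}. Let $G_k$ be the complement of the graph in Theorem~\ref{thm:kim}. Then $\omega(G_k)\le k$ and $\alpha(G_k)\le2$. So $G_k$ is $P_5$-free, and $\chi(G_k)\ge|V(G_k)|/2$.
\end{proof}

Next we obtain the theorem of Nguyen, Scott and Seymour \cite{NSS} with the optimal exponent.

\begin{cor}\label{cor:eh}
Every $P_5$-free graph with $n$ vertices has a clique or a stable set of size at least $n^{1/3}$. The statement is false for every exponent larger than $1/3$.
\end{cor}
\begin{proof}
By Corollary~\ref{cor:main}, such a graph $G$ has $n\le\alpha(G)\chi(G)\le\alpha(G)\omega(G)^2$. For the second assertion, take the disjoint union of $k$ copies of the graph $G_k$ from the previous proof. It is $P_5$-free and has $\Omega(k^3/\log k)$ vertices, while its cliques and stable sets have at most $2k$ vertices.
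\end{proof}

Finally, we combine our bound with the known one for the fork.

\begin{cor}\label{cor:trees}
For a tree $T$, the following are equivalent.
\begin{itemize}\itemsep=0pt
\item[(a)] $T$ is an induced subgraph of $P_5$ or of the fork.
\item[(b)] Every $T$-free graph $G$ satisfies $\chi(G)\le\binom{\omega(G)+1}{2}$.
\item[(c)] For some constant $c$, every $T$-free graph $G$ satisfies $\chi(G)\le c\,\omega(G)^2$.
\end{itemize}
\end{cor}
\begin{proof}
By Corollary~\ref{cor:main} and Theorem~\ref{thm:fork}, (a) implies (b). Clearly (b) implies (c). Suppose that (a) fails. Then $T=K_{1,4}$ or $T$ has at least six vertices. In the first case let $F=K_4$. In the second, let $F$ be the complement of a six-vertex subtree of $T$, so that $F$ has ten edges. In both cases $F$ is a subgraph of $\overline{T}$, and the exponent in Theorem~\ref{thm:ramsey} is at least $9/4$.

Let $J$ be the graph given by that theorem for a large $k$, and put $G=\overline{J}$. Then $G$ is $T$-free and $\omega(G)\le k$. Also $\alpha(G)\le5$, because $F$ is a subgraph of $K_6$. Hence $\chi(G)\ge|V(G)|/5=\Omega\bigl((k/\log k)^{9/4}\bigr)$, and (c) fails.
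\end{proof}

\section{Concluding remarks and open problems}

We have shown that Wagon's bound for $2K_2$-free graphs holds, unchanged, for all $P_5$-free graphs. This determines the exponent in Problem~\ref{prob:gy}, but it leaves a logarithmic gap in Corollary~\ref{cor:order}.

\begin{problem}
Does every $P_5$-free graph with clique number $\omega\ge2$ have chromatic number $O(\omega^2/\log\omega)$?
\end{problem}

Small clique numbers are also of interest. Our bound is attained by $C_5$ when $\omega=2$. For $\omega=3$ it gives $6$, whereas the correct value is $5$ \cite{ELMM}. For $\omega=4$ it gives $10$, improving the bound $15$ of \cite{ELMM}.

\medskip
Our proof does not show that $P_5$-free graphs are perfectly divisible. The two properties are nevertheless related. Following \cite{CS}, call $G$ \emph{perfectly weight divisible} if, for each weighting $w$ that is not identically zero, there is a set $B\subseteq V(G)$ that induces a perfect graph and meets every clique of maximum weight.

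\begin{proposition}
If $G$ is perfectly weight divisible, then for every weighting $w$ there is a triangular coloring of $(G,w)$ with at most $\tau(\omega(G,w))$ colors.
\end{proposition}
\begin{proof}
We use induction on $k=\omega(G,w)$, the case $k=0$ being trivial. Let $B$ be as in the definition. Replacing vertices by cliques preserves perfection \cite{Lovasz}. So, using $k$ colors, we can give $w(v)$ colors to each $v\in B$ with adjacent vertices receiving disjoint sets. Obtain $w'$ from $w$ by lowering each positive weight in $B$ by one. Every clique of weight $k$ meets $B$ in a vertex of positive weight, so $\omega(G,w')\le k-1$. Color $(G,w')$ by induction with at most $\tau(k-1)$ new colors. Since $n+\tau(n-1)=\tau(n)$ for $n\ge1$, the two assignments together give the required coloring.
\end{proof}

Thus Theorem~\ref{thm:main} gives the numerical consequence of perfect divisibility for all weightings, and the structural question of Ho\`ang \cite{Hoang26} is what remains.

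\begin{problem}
Is every $P_5$-free graph perfectly divisible?
\end{problem}

Lastly, our argument starts from a clique of maximum weight, which is NP-hard to find in $P_5$-free graphs.

\begin{problem}
Is there a polynomial-time algorithm that, given a $P_5$-free graph, finds a clique of some size $k$ together with a coloring that uses at most $\binom{k+1}{2}$ colors?
\end{problem}

\end{document}
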